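# The rate $h^{1/2}$ for monotone difference schemes for strongly degenerate convection–diffusion equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the standard monotone difference schemes for $u_t+\operatorname{div}f(u)=\Delta A(u)$, with $A$ Lipschitz and nondecreasing, converge to the entropy solution at rate $h^{1/2}$ in $L^1(\mathbb R^d)$. This holds in every dimension and for all data in $L^1\cap L^\infty\cap BV$. The exponent is optimal. The best previous exponents were $1/3$ in one dimension and $2/(19+d)$ in dimension $d$. We also obtain rates for anisotropic diffusion. The main tool is an $L^1$ estimate resembling Gyöngy's absorption argument for degenerate stochastic difference schemes.

## 1. Introduction

### The problem and previous results

Consider
$$
u_t+\operatorname{div}f(u)=\Delta A(u),\qquad u(0)=u_0,\qquad x\in\mathbb R^d, \tag{1.1}
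$$
where $A$ is nondecreasing and may be constant on intervals. Solutions can have shocks and are understood in the entropy sense [3, 5]. Monotone difference schemes are known to converge [10, 14]. Finding error estimates for general nonlinear $f$ and $A$ is described in [15] as "a long standing open problem in numerical analysis". The known $L^1$ rates in the mesh size $h$, for $BV$ data, are as follows.

| Setting | Exponent | Source |
|---|---|---|
| $A=0$ | $1/2$, optimal | Kuznetsov [17]; optimality in [18, 19] |
| $d=1$ | $1/11$ | Karlsen–Koley–Risebro [13] |
| $d=1$, $A(u_0)_x\in BV$ | $1/3$ | Karlsen–Risebro–Storrøsten [15] |
| any $d$, local error, semi-discrete scheme | $2/(19+d)$ | Karlsen–Risebro–Storrøsten [16] |

The last two results assume $C^1$ nonlinearities and numerical fluxes of the split form $F_1(r)+F_2(r')$. The exponent $1/2$ was also known for linear $A$ in one dimension [13], for linear equations [4], and for the vanishing viscosity approximation [7, 11]. The optimal rate for difference schemes is left open in [16]. We show that it is $1/2$.

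### Setting

Much of the argument applies to the more general equation
$$
u_t+\operatorname{div}f(u)=\sum_{j=1}^m\partial_{\lambda_j}^2A_j(u),\qquad \lambda_j\in\mathbb Z^d\setminus\{0\}. \tag{1.2}
$$
Equation (1.1) is the case $m=d$, $\lambda_j=e_j$, $A_j=A$.

Fix a compact interval $I\ni0$. We assume throughout:

* Each $A_j:I\to\mathbb R$ is nondecreasing and $a$-Lipschitz, with $A_j(0)=0$.
* Each numerical flux $F_i:I^2\to\mathbb R$ is nondecreasing in its first argument, nonincreasing in its second, and $b$-Lipschitz in each. Also $F_i(r,r)=f_i(r)$ and $f(0)=0$.

Write $\|\cdot\|$ for the $L^1(\mathbb R^d)$ norm, and set
$$
X=\{u\in L^1:u\in I\text{ a.e.}\},\qquad V(u)=\sum_i|\partial_iu|(\mathbb R^d),\qquad \omega(t)=bt+\sqrt{at}.
$$
Let $\delta_zu=u(\cdot+z)-u$, so that $\|\delta_zu\|\le|z|V(u)$. Define
$$
\Delta_{j,h}=h^{-2}(\delta_{h\lambda_j}+\delta_{-h\lambda_j}),\qquad
K_h(u)=h^{-1}\sum_i\delta_{-he_i}F_i\big(u,u(\cdot+he_i)\big),
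$$
$$
G_h(u)=K_h(u)+\sum_j\Delta_{j,h}A_j(u).
$$

The *semi-discrete scheme* is $u'=G_h(u)$, with solution operator $S_h(t)$. The *implicit scheme* has one-step map $T=(\mathrm{Id}-\tau G_h)^{-1}$, for any $\tau>0$. The *explicit scheme* has $T=\mathrm{Id}+\tau G_h$ and is always taken under the usual CFL condition
$$
\tau\,(2db/h+2ma/h^2)\le1. \tag{1.3}
$$
We write $S(t)$ for the entropy solution operator. Constants $C$ depend only on $d$ and the vectors $\lambda_j$.

### Results

**Theorem 1.** Consider (1.1). Let $u_0\in X$ with $V_0=V(u_0)<\infty$, and let $h,t>0$.

(a) The semi-discrete scheme satisfies
$$
\|S_h(t)u_0-S(t)u_0\|\le CV_0\sqrt{h\,\omega(t)}.
$$

(b) For the explicit scheme and $t=n\tau$, the same bound holds for $\|T^nu_0-S(t)u_0\|$.

(c) For the implicit scheme and $t=n\tau$,
$$
\|T^nu_0-S(t)u_0\|\le CV_0\Big(\sqrt{h\,\omega(t)}+b\sqrt{\tau t}+\sqrt{a\tau}\,(1+\log n)\Big).
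$$
If $\Delta A(u_0)$ is a finite measure, the term containing the logarithm can be replaced by $C\sqrt{\tau t}\,|\Delta A(u_0)|(\mathbb R^d)$.

On functions that are constant on the grid cells, these operators are exactly the usual grid schemes. They are nonexpansive in $L^1$, and replacing $u_0$ by its cell averages changes it by at most $ChV_0$. Hence the semi-discrete or explicit grid solution $u_h$ satisfies
$$
\|u_h(t)-u(t)\|_{L^1(\mathbb R^d)}\le C_d\,V(u_0)\Big(h+\sqrt{h\,(bt+\sqrt{at})}\Big).
$$
This bound is uniform as the diffusion vanishes.

The exponent cannot be improved in this class, which contains the case $A=0$. For example, take $d=1$, $F(r,r')=r$ and $u_0=1_{[0,1]}$. Then $S_h(t)u_0(x)=\mathbb E\,u_0(x-hN)$, with $N$ Poisson of mean $t/h$. The exact solution vanishes on $\{x<t\}$, while the numerical solution has mass $\mathbb E\min\{1,(t-hN)^+\}\sim\sqrt{ht/2\pi}$ there.

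For nonlinear anisotropic degenerate diffusion we know of no previous rate for difference schemes.

**Theorem 2.** Consider (1.2). Suppose each $a_j=A_j'$ is continuous and of bounded variation on $I$. Put $\ell(\eta)=\sum_j\operatorname{Var}_I\log(a_j+\eta)$. For $u_0\in X$ with $V_0=V(u_0)<\infty$, and all $h,t,\eta>0$,
$$
\|S_h(t)u_0-S(t)u_0\|\le CV_0\sqrt{t(\eta+bh)}+C\sqrt{hV_0\|u_0\|\,(1+\ell(\eta))}.
$$
In particular, as $h\to0$ the error is

* $O(\sqrt{h\log(1/h)})$ if each $a_j$ is monotone on each of finitely many intervals covering $I$;
* $O(h^{1/3})$ if each $\sqrt{a_j}$ has bounded variation;
* $O(h^{1/4})$ in all cases.

We do not claim that the rates in Theorem 2, or the logarithm in Theorem 1(c), are optimal.

### The method

The whole-space setting comes from Gyöngy's work on linear degenerate stochastic PDEs [12]. Following Krylov, he regards a difference scheme as an equation on all of $\mathbb R^d$. His energy estimate contains terms that the available norms do not control. He absorbs them pointwise into the scheme's own degenerate dissipation, using a discrete form of Oleinik's inequality [12, Lemmas 3.7 and 4.3]. For a smooth nonnegative matrix $\mathfrak a$ and a symmetric matrix $U$, it has the form
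$$
|h^{-1}(\delta_{h\lambda}\mathfrak a^{ij})U^{ij}|^2\le C\,\mathfrak a^{ij}U^{ik}U^{jk}+Ch^2|U|^2 .
$$
The small remainder compensates for the lack of an exact discrete calculus.

Our nonlinear $L^1$ argument has a similar absorption step, in which Lemma 4 below takes the place of Oleinik's inequality. Working on all of $\mathbb R^d$, we use it to compare the meshes $h$ and $2h$. The difference of the two diffusion operators is absorbed, with constant exactly one, into the dissipation of the coarser scheme (Proposition 5). This avoids matching a discrete dissipation with a continuous one, which is the main obstacle in [15, 16].

## 2. Standard facts

**Lemma 1.** Let $T$ be the explicit or implicit step, and let $g\in X$ with $V(g)<\infty$.

(i) The maps $S_h(t),T:X\to X$ are well defined and nonexpansive. They preserve integrals, commute with translations, and do not increase $V$. Moreover, $\|G_h(S_h(t)g)\|\le\|G_h(g)\|$.

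(ii) We have $\|K_h(g)\|\le2bV(g)$, $\ \|S_h(t)g-g\|\le CV(g)\omega(t)$, and $\|Tg-g\|\le CV(g)\omega(\tau)$.

(iii) We have $\|T^ng-S_h(n\tau)g\|\le2\tau\sqrt n\,\|G_h(g)\|$.

(iv) Let $\Lambda$ be continuous and nondecreasing on $I$, with $\Lambda(0)=0$. Then $u(s)=S_h(s)g$ satisfies
$$
h^{-2}\sum_j\int_0^t\!\!\int\delta_{h\lambda_j}\Lambda(u)\;\delta_{h\lambda_j}A_j(u)\,dx\,ds\le\|\Lambda\|_\infty\|g\|.
$$

*Proof.* (i) Let $\tau_0$ satisfy (1.3) and put $E=\mathrm{Id}+\tau_0G_h$. This map preserves order, constants and integrals. Hence it maps $X$ to $X$ and, as in [9],
$$
\|(Eu-Ev)^+\|\le\int\big(E(u\vee v)-Ev\big)=\|(u-v)^+\|.
$$
The semi-discrete and implicit equations can be written as
$$
u(t)=e^{-t/\tau_0}g+\frac1{\tau_0}\int_0^te^{-(t-s)/\tau_0}Eu(s)\,ds,
\qquad u=\frac{\tau_0g+\tau Eu}{\tau_0+\tau}.
$$
Since $X$ is closed and convex, the contraction principle gives unique solutions, which inherit the stated properties from $E$. In particular, $S_h(\cdot)g\in C^1([0,\infty);L^1)$. Nonexpansiveness applied to space and time translates gives the bounds on $V$ and $G_h$.

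(ii) The first bound is immediate. Let $\rho$ be a mollifier of radius $\varepsilon$. Since $\delta_z+\delta_{-z}=-\delta_{-z}\delta_z$, we have $\|\rho*G_h(u)\|\le CV(u)(b+a/\varepsilon)$. Therefore
$$
\|S_h(t)g-g\|\le CV(g)(\varepsilon+bt+at/\varepsilon).
$$
Minimize over $\varepsilon$. The proof for $T$ is the same.

(iii) We use two classical estimates in Banach spaces. If $T$ is nonexpansive on a closed convex set and $w'=Tw-w$, $w(0)=g$, then $\|w(n)-T^ng\|\le\sqrt n\,\|Tg-g\|$ [2, Chapter I]. This gives the explicit case. For an accretive operator $-G$ satisfying the range condition, $(\mathrm{Id}-\frac tnG)^{-n}g$ is within $2tn^{-1/2}\|G(g)\|$ of the solution of $u'=G(u)$, $u(0)=g$, at time $t$ [8]. By (i), this gives the implicit case.

(iv) Define
$$
\Psi_i(r)=\int_0^rf_i\,d\Lambda,\qquad B_j(r)=\int_0^r\Lambda\,dA_j,\qquad
Q_i=\Lambda(u)F_i\big(u,u(\cdot+he_i)\big)-\Psi_i(u),
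$$
$$
n_{j,w}(x)=\int_{u(x)}^{u(x+w)}\big(\Lambda(\xi)-\Lambda(u(x))\big)\,dA_j(\xi)\ge0 .
$$
Monotonicity of $F_i$ gives $F_i(r,r')(\Lambda(r')-\Lambda(r))\le\Psi_i(r')-\Psi_i(r)$. Also $\Lambda(u)\delta_wA_j(u)=\delta_wB_j(u)-n_{j,w}$. Thus
$$
\Lambda(u)G_h(u)\le h^{-1}\sum_i\delta_{-he_i}Q_i+\sum_j\Delta_{j,h}B_j(u)-h^{-2}\sum_{j,\pm}n_{j,\pm h\lambda_j}. \tag{2.1}
$$
Directly from the definition,
$$
n_{j,w}(x)+n_{j,-w}(x+w)=\delta_w\Lambda(u)(x)\,\delta_wA_j(u)(x). \tag{2.2}
$$
The left side of (2.1) is $\partial_s\int_0^u\Lambda$, and $0\le\int_0^r\Lambda\le\|\Lambda\|_\infty|r|$. Integrating in $x$ and $s$ proves (iv). ∎

**Lemma 2.** Let $g\in X$ with $V(g)<\infty$. For each $t$, $S_h(t)g\to S(t)g$ in $L^1_{\rm loc}$ as $h\to0$. Moreover, $S(t)g\in X$, $V(S(t)g)\le V(g)$, $\|S(t)g-g\|\le CV(g)\omega(t)$, and $S(t+s)g=S(t)S(s)g$.

This is the usual qualitative convergence theorem. The Appendix gives a proof under our hypotheses.

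## 3. Doubling of variables

Fix a smooth even probability density $\rho_1$ supported in the unit ball, and put $\rho=\varepsilon^{-d}\rho_1(\cdot/\varepsilon)$. Then
$$
\kappa_z:=\|\delta_z\rho\|\le C|z|/\varepsilon .
$$
For $u,v\in X$, write
$$
H(x,y)=1_{\{u(x)>v(y)\}},\qquad\langle q\rangle=\iint q(x,y)\rho(x-y)\,dx\,dy .
$$

Suppose $u(s),v(s)$ are $C^1$ curves in $X$ that start at $g$, conserve the integral, and have variation at most $V(g)$. Put $P=\langle(u(x)-v(y))^+\rangle$. Then $P(0)\le\varepsilon V(g)$ and
$$
\|u-v\|=2\|(u-v)^+\|\le2P+2\varepsilon V(g).
$$
The chain rule in time gives
$$
\|u(t)-v(t)\|\le4\varepsilon V(g)+2\int_0^t\big\langle H\,[u'(s,x)-v'(s,y)]\big\rangle\,ds. \tag{3.1}
$$

We also record that every Lipschitz function $\Pi$ on $\mathbb R^d$ satisfies
$$
\Big|\int\Pi\,(\delta_w+\delta_{-w})\rho\Big|=\Big|\int\delta_w\Pi\;\delta_w\rho\Big|\le C\operatorname{Lip}(\Pi)\,|w|^2/\varepsilon. \tag{3.2}
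$$

Convection is handled by Kuznetsov's argument [17].

**Lemma 3.** For $u,v\in X\cap BV$ and $k,l>0$,
$$
\big\langle H\,[K_k(u)(x)-K_l(v)(y)]\big\rangle\le Cb\,(k+l)\,(V(u)+V(v))/\varepsilon .
$$

*Proof.* The value $K_k(u)(x)$ is nondecreasing in the neighbouring values of $u$ and vanishes on constants. Hence, for $c\in I$,
$$
1_{\{u>c\}}K_k(u)\le K_k(u\vee c),\qquad-1_{\{v<c\}}K_l(v)\le-K_l(v\wedge c).
$$
Take $c=v(y)$ in the first inequality and $c=u(x)$ in the second. After summation by parts, the quantity to be estimated is at most
$$
\sum_i\iint\Big[q_i^+\,k^{-1}(\delta_{ke_i}\rho)(x-y)+q_i^-\,l^{-1}(\delta_{-le_i}\rho)(x-y)\Big]dx\,dy,
$$
where
$$
\begin{aligned}
q_i^+&=F_i\big(u(x)\vee v(y),\,u(x+ke_i)\vee v(y)\big)-f_i(v(y)),\\
q_i^-&=f_i(u(x))-F_i\big(v(y)\wedge u(x),\,v(y+le_i)\wedge u(x)\big).
\end{aligned}
$$
Put $q_i=f_i(u(x)\vee v(y))-f_i(v(y))=f_i(u(x))-f_i(u(x)\wedge v(y))$. Then
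$$
|q_i^+-q_i|\le b|\delta_{ke_i}u(x)|,\qquad|q_i^--q_i|\le b|\delta_{le_i}v(y)|.
$$
So replacing $q_i^\pm$ by $q_i$ costs at most $Cb(kV(u)+lV(v))/\varepsilon$.

What remains is $\sum_i\int\Pi_i\,\partial_i\tilde\rho_i$, where
$$
\Pi_i(\xi)=\int q_i(y+\xi,y)\,dy,\qquad
\tilde\rho_i=\int_0^1\big[\rho(\cdot+ske_i)-\rho(\cdot-sle_i)\big]ds .
$$
We have $\operatorname{Lip}(\Pi_i)\le2bV(u)$ and $\|\tilde\rho_i\|\le C(k+l)/\varepsilon$. Integration by parts finishes the proof. ∎

## 4. The absorption inequality

In this section $u,v\in X$ are arbitrary and $A$ is one of the $A_j$. Put
$$
W=A(u),\qquad Z(x,y)=A(u(x))-A(v(y)),\qquad\varphi(x)=\int H(x,y)\rho(x-y)\,dy.
$$
The *dissipation on the edge* from $x$ to $x+z$ is
$$
D_z(x)=\int\big[H(x+z,y+z)-H(x,y)\big]\big[Z(x+z,y+z)-Z(x,y)\big]\rho(x-y)\,dy .
$$
Since $Z\ge0$ where $H=1$ and $Z\le0$ where $H=0$, the integrand is nonnegative. Summation by parts along $(z,z)$, as for nonlocal diffusions [6], gives
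$$
\big\langle H\,[(\delta_z+\delta_{-z})A(u)(x)-(\delta_z+\delta_{-z})A(v)(y)]\big\rangle=-\int D_z\,dx. \tag{4.1}
$$

**Lemma 4.** Let $\sigma=1$ if $u(x+z)\ge u(x)$, and $\sigma=-1$ otherwise. Then
$$
\sigma\,\delta_z\varphi(x)\ge-\kappa_z, \tag{4.2}
$$
$$
|\delta_zW(x)|\,\big(|\delta_z\varphi(x)|-3\kappa_z\big)^+\le D_z(x). \tag{4.3}
$$

*Proof.* We have $D_{-z}(x+z)=D_z(x)$ and $\kappa_{-z}=\kappa_z$. Reversing the edge if necessary, we may assume $\alpha:=u(x)\le\beta:=u(x+z)$. Put
$$
J=A(\beta)-A(\alpha),\qquad\mu=\int1_{[\alpha,\beta)}(v(y))\,\rho(x-y)\,dy\ge0 .
$$
By the definition of $\varphi$, $|\delta_z\varphi(x)-\mu|\le\kappa_z$. This proves (4.2).

Define
$$
\Gamma(r)=\begin{cases}0,&r<\alpha,\\ A(r)-A(\alpha),&\alpha\le r<\beta,\\ 2J,&r\ge\beta,\end{cases}
$$
$$
\mathcal E(r,r')=\big(1_{\{r'<\beta\}}-1_{\{r<\alpha\}}\big)\big(J+A(r)-A(r')\big).
$$
Then $0\le\Gamma\le2J$, $\ \mathcal E\ge0$, and $D_z(x)=\int\mathcal E(v(y),v(y+z))\rho(x-y)\,dy$. We claim that, for all $r,r'\in I$,
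$$
J\,1_{[\alpha,\beta)}(r)+\Gamma(r)\le\mathcal E(r,r')+\Gamma(r'). \tag{4.4}
$$
There are three cases.

* If $r<\alpha$, the left side is zero.
* If $r'\ge\beta$, the right side is at least $2J$, and the left side is at most $2J$.
* If $r\ge\alpha$ and $r'<\beta$, then $\mathcal E=J+A(r)-A(r')$ and $\Gamma(r')\ge A(r')-A(\alpha)$. So the right side is at least $J+A(r)-A(\alpha)$. This equals the left side when $r<\beta$, and is at least $2J$ when $r\ge\beta$.

Take $r=v(y)$ and $r'=v(y+z)$ in (4.4), and integrate against $\rho(x-y)\,dy$. Moving the difference onto $\rho$ gives
$$
J\mu\le D_z(x)+\int\delta_z\big(\Gamma(v)\big)(y)\,\rho(x-y)\,dy\le D_z(x)+2J\kappa_z .
$$
Since $|\delta_z\varphi(x)|\le\mu+\kappa_z$ and $D_z\ge0$, (4.3) follows. ∎

**Proposition 5.** For all $u,v\in X$ and $h,\varepsilon>0$,
$$
\big\langle H\,[\Delta_{j,h}A_j(u)(x)-\Delta_{j,2h}A_j(v)(y)]\big\rangle\le\frac C{h\varepsilon}\,\big\|\delta_{h\lambda_j}^3A_j(u)\big\|. \tag{4.5}
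$$

*Proof.* Put $z=h\lambda_j$, $\kappa=\kappa_z$, $p=\delta_zW$ and
$$
R(x)=p(x+z)-2p(x)+p(x-z)=\delta_z^3W(x-z).
$$
We have the operator identity
$$
\Delta_{j,h}=\Delta_{j,2h}-\frac1{4h^2}(\delta_z+\delta_{-z})^2 .
$$
By (4.1) with $2z$ in place of $z$, and one summation by parts, the left side of (4.5) equals
$$
\frac1{4h^2}\Big(\int R\,\delta_z\varphi\,dx-\int D_{2z}\,dx\Big).
$$
Since $\kappa\le Ch/\varepsilon$, it suffices to prove
$$
\int R\,\delta_z\varphi\,dx\le\int D_{2z}\,dx+7\kappa\|R\|. \tag{4.6}
$$

Let $\sigma(x)$ be as in Lemma 4, so that $\sigma p=|p|$. Set $\gamma=(\sigma\delta_z\varphi-7\kappa)^+$. By (4.2), $|\sigma\delta_z\varphi-\gamma|\le7\kappa$. Therefore
$$
R\,\delta_z\varphi\le\gamma\,\sigma R+7\kappa|R| .
$$
Write $\sigma R=R_++R_-$, where
$$
R_\pm(x)=\sigma(x)p(x\pm z)-|p(x)| .
$$

Suppose $R_+(x)>0$. Then $p(x+z)$ is nonzero with sign $\sigma(x)$, so $\sigma(x+z)=\sigma(x)$. Also $|p(x+z)|>|p(x)|$ and
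$$
R_+(x)\le|p(x)|+|p(x+z)|=|\delta_{2z}W(x)| .
$$
Applying (4.2) at $x+z$ gives
$$
\sigma(x)\delta_{2z}\varphi(x)\ge\sigma(x)\delta_z\varphi(x)-\kappa.
$$
As $\kappa_{2z}\le2\kappa$, it follows that $\gamma(x)\le(|\delta_{2z}\varphi(x)|-3\kappa_{2z})^+$. Now (4.3), for the edge from $x$ to $x+2z$, yields
$$
\gamma(x)R_+(x)\le D_{2z}(x)\,1_{\{|p(x+z)|>|p(x)|\}} .
$$
This inequality is trivial when $R_+(x)\le0$.

The same argument for the edge from $x-z$ to $x+z$ gives
$$
\gamma(x)R_-(x)\le D_{2z}(x-z)\,1_{\{|p(x-z)|>|p(x)|\}} .
$$
Integrate both inequalities, and translate by $z$ in the second:
$$
\int\gamma\,\sigma R\,dx\le\int D_{2z}(x)\Big(1_{\{|p(x+z)|>|p(x)|\}}+1_{\{|p(x)|>|p(x+z)|\}}\Big)dx\le\int D_{2z}\,dx .
$$
This proves (4.6). ∎

Combining (3.1), Lemma 3 and Proposition 5, we obtain for $g\in X\cap BV$ and every $\varepsilon>0$
$$
\|S_h(t)g-S_{2h}(t)g\|\le4\varepsilon V(g)+\frac{Ch}\varepsilon\Big(btV(g)+h^{-2}\sum_j\int_0^t\big\|\delta^3_{h\lambda_j}A_j(S_h(s)g)\big\|\,ds\Big). \tag{4.7}
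$$

## 5. Proof of Theorem 1

### Two linear estimates

The operator $e^{s\delta_z}$ averages the translations by $nz$ with the Poisson weights $\pi_n=e^{-s}s^n/n!$. It is therefore a contraction on $L^1$ and on $L^\infty$. In either operator norm,
$$
\|\delta_ze^{s\delta_z}\|_{\rm op}\le\sum_n\pi_n|n/s-1|\le\min(2,s^{-1/2}).
$$
For $z=\pm h\lambda_j$ we have $e^{s\Delta_{j,h}}=e^{sh^{-2}\delta_z}e^{sh^{-2}\delta_{-z}}$. Splitting the first factor into three equal parts gives
$$
\|\delta_z^3e^{s\Delta_{j,h}}\|_{\rm op}\le\min\big(8,(3h^2/s)^{3/2}\big).
$$
Using also $h^2\Delta_{j,h}=-\delta_z\delta_{-z}$, we get
$$
\int_0^\infty\|\delta_z^3e^{s\Delta_{j,h}}\|_{\rm op}\,ds\le Ch^2,\qquad
\|s\Delta_{j,h}e^{s\Delta_{j,h}}\|_{\rm op}\le1. \tag{5.1}
$$

For the rest of this section we consider (1.1) and write $\Delta_h=\sum_j\Delta_{j,h}$.

**Lemma 6.** For $W\in L^1$,
$$
\|\delta_{he_j}^3W\|\le Ch^2\|\Delta_hW\|.
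$$
If $\Delta W$ is a finite measure, then $\|\Delta_hW\|\le C|\Delta W|(\mathbb R^d)$.

*Proof.* All the operators commute, and $\delta_{he_j}^3e^{s\Delta_h}W\to0$ as $s\to\infty$. Hence
$$
\delta_{he_j}^3W=-\int_0^\infty\delta_{he_j}^3e^{s\Delta_h}\Delta_hW\,ds,
$$
and (5.1) gives the first bound.

Let $\Phi$ be the fundamental solution of the Laplacian. It is locally integrable and harmonic away from $0$. Taylor's formula gives $\Delta_1\Phi(x)=O(|x|^{-d-2})$ for $|x|\ge2$, so $\Delta_1\Phi\in L^1$. By scaling, $\|\Delta_h\Phi\|=\|\Delta_1\Phi\|$. Taking Fourier transforms shows that $\Delta_hW=(\Delta_h\Phi)*\Delta W$, which gives the second bound. ∎

### Step 1: well-prepared data

Put $M(g)=bV(g)+|\Delta A(g)|(\mathbb R^d)$. Suppose $g\in X\cap BV$ and $M(g)<\infty$. By Lemmas 1 and 6,
$$
\|G_h(g)\|\le CM(g),\qquad
\|\Delta_hA(S_h(s)g)\|\le\|G_h(g)\|+2bV(g)\le CM(g). \tag{5.2}
$$
So Lemma 6 bounds the bracket in (4.7) by $CtM(g)$. Minimizing over $\varepsilon$ gives
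$$
\|S_h(t)g-S_{2h}(t)g\|\le C\sqrt{ht\,V(g)M(g)} .
$$
Apply this with $h/2,h/4,\dots$ in place of $h$ and sum. Lemma 2 and Fatou's lemma yield
$$
\|S_h(t)g-S(t)g\|\le C\sqrt{ht\,V(g)M(g)}. \tag{5.3}
$$

### Step 2: the exact solution is well prepared at positive times

We claim that
$$
M(S(t)u_0)\le CV_0\,\omega(t)/t. \tag{5.4}
$$
The argument rescales time and uses a special case of the continuous dependence estimate of Cockburn and Gripenberg [7]. We derive that case from the scheme.

Let $1<\theta<2$, $u(s)=S_h(s)u_0$ and $v(s)=S_{\theta h}(\theta^2s)u_0$. Then
$$
v'=\theta^2K_{\theta h}(v)+h^{-2}\sum_{i,\pm}\delta_{\pm\theta he_i}A(v).
$$
By Lemmas 1 and 3, convection contributes at most $CbV_0(h/\varepsilon+\theta-1)$ to the integrand in (3.1).

For diffusion, $HZ=Z^+$ gives
$$
H(x,y)\,[\delta_zA(u)(x)-\delta_{\theta z}A(v)(y)]\le Z^+(x+z,y+\theta z)-Z^+(x,y).
$$
Sum over $z=\pm he_i$ and integrate against $\rho(x-y)$. The right side becomes $\int\Pi\,(\delta_w+\delta_{-w})\rho$, where
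$$
w=(\theta-1)he_i,\qquad\Pi(\xi)=\int Z^+(y+\xi,y)\,dy,\qquad\operatorname{Lip}(\Pi)\le aV_0 .
$$
By (3.2), diffusion contributes at most $CaV_0(\theta-1)^2/\varepsilon$.

Insert both bounds in (3.1), let $h\to0$, and minimize over $\varepsilon$. We obtain
$$
\|S(\theta^2t)u_0-S(t)u_0\|\le C(\theta-1)V_0\,\omega(t). \tag{5.5}
$$

Now write $u(t)=S(t)u_0$ and let $\chi\in C_c^\infty(\mathbb R^d)$. By the weak formulation, $t\mapsto\int u(t)\chi$ is $C^1$, with derivative $\int(f(u)\cdot\nabla\chi+A(u)\Delta\chi)$. Divide (5.5) by $(\theta^2-1)t$ and let $\theta\downarrow1$. This bounds the absolute value of that derivative by $CV_0\|\chi\|_\infty\,\omega(t)/t$. Since $|\int f(u)\cdot\nabla\chi|\le2bV_0\|\chi\|_\infty$, (5.4) follows.

### Step 3: restarting at dyadic times

(a) Let $\operatorname{err}(s)=\|S_h(s)u_0-S(s)u_0\|$. For $0<s\le s'\le2s$, put $g=S(s)u_0$. Nonexpansiveness, (5.3) and (5.4) give
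$$
\operatorname{err}(s')\le\operatorname{err}(s)+\|S_h(s'-s)g-S(s'-s)g\|\le\operatorname{err}(s)+CV_0\sqrt{h\,\omega(s)} .
$$
We have $\operatorname{err}(s)\to0$ as $s\to0$, and $\omega(s/2)\le\omega(s)/\sqrt2$. Summing over $s=2^{-k}t$, $k\ge1$, proves (a).

(c) Let $T$ be either step, and now set $\operatorname{err}(k\tau)=\|T^ku_0-S(k\tau)u_0\|$. Let $s\le s'\le2s$ be positive multiples of $\tau$. By Lemma 1(iii) and (5.2), the preceding recursion acquires the extra term $C\sqrt{\tau s}\,M(S(s)u_0)$. Hence
$$
\operatorname{err}(s')\le\operatorname{err}(s)+CV_0\big(\sqrt{h\,\omega(s)}+b\sqrt{\tau s}+\sqrt{a\tau}\big).
$$
Lemmas 1 and 2 give $\operatorname{err}(\tau)\le CV_0\,\omega(\tau)$. Sum along the times $\tau,2\tau,4\tau,\dots,2^k\tau,n\tau$, where $2^k\le n<2^{k+1}$. This proves the first bound in (c), for both schemes. The last assertion of (c) follows directly from (a), Lemma 1(iii) and (5.2).

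(b) Under (1.3) we have $b\tau\le h$ and $a\tau\le h^2$. Therefore
$$
b\sqrt{\tau t}\le\sqrt{h\,bt},\qquad
\sqrt{a\tau}\,(1+\log n)\le C\sqrt{a\tau}\,n^{1/4}\le C\sqrt h\,(at)^{1/4}.
$$
So the bound just proved reduces to (b). ∎

## 6. Proof of Theorem 2

Lemma 6 does not apply when the $A_j$ differ. We replace it by a duality argument in the spirit of the kinetic formulation [5].

**Lemma 7.** Suppose the $a_j$ are positive, continuous and of bounded variation. Put $\ell=\sum_j\operatorname{Var}_I\log a_j$. For $g\in X\cap BV$, $u(s)=S_h(s)g$ and each $k$,
$$
\int_0^t\|\delta_{h\lambda_k}^3A_k(u(s))\|\,ds\le Ch^2\big((1+\ell)\|g\|+btV(g)\big).
$$

*Proof.* Let $z=h\lambda_k$ and take $\chi\in C_c((0,t)\times\mathbb R^d)$ with $|\chi|\le1$. For $c\in(0,\infty)^m$, put $L_c=\sum_jc_j\Delta_{j,h}$ and
$$
\psi_c(s)=c_k\int_0^{t-s}\delta_{-z}^3e^{rL_c}\chi(s+r)\,dr .
$$
Then $\partial_s\psi_c+L_c\psi_c=-c_k\delta_{-z}^3\chi$ and $\psi_c(t)=0$. By (5.1), $|\psi_c|\le Ch^2$. Moreover,
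$$
c_j\partial_{c_j}e^{rL_c}=e^{rL_c/2}\,\big(rc_j\Delta_{j,h}e^{rL_c/2}\big),
$$
and the last factor has norm at most $2$. So (5.1) also gives $|c_j\partial_{c_j}\psi_c|\le Ch^2$.

Let $\psi(s,x,\xi)$ be $\psi_c(s,x)$ evaluated at $c=(a_1(\xi),\dots,a_m(\xi))$. Let $\Lambda(\xi)$ be $\operatorname{sign}\xi$ times the sum of the variations of the functions $\log a_j$ between $0$ and $\xi$. Then $\Lambda$ is continuous and nondecreasing, $|\Lambda|\le\ell$, and
$$
|\psi|\le Ch^2,\qquad|\psi(s,x,\xi)-\psi(s,x,\xi')|\le Ch^2|\Lambda(\xi)-\Lambda(\xi')|. \tag{6.1}
$$

Set $Y(s)=\int\!\int_0^{u(s,x)}\psi(s,x,\xi)\,d\xi\,dx$. Differentiate, use the equations for $u$ and $\psi$, and sum by parts. Suppressing $s$, we obtain
$$
\begin{aligned}
Y'={}&-\int\chi\,\delta_z^3A_k(u)\,dx+\int\psi(x,u(x))K_h(u)\,dx\\
&-h^{-2}\sum_{j,\pm}\int\!\!\int_{u(x)}^{u(x\pm h\lambda_j)}\big[\psi(x,\xi)-\psi(x,u(x))\big]\,dA_j(\xi)\,dx .
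\end{aligned}
$$
The second term has absolute value at most $Ch^2bV(g)$. By (6.1) and (2.2), the last term has absolute value at most
$$
C\sum_j\int\delta_{h\lambda_j}\Lambda(u)\,\delta_{h\lambda_j}A_j(u)\,dx.
$$
By Lemma 1(iv), the time integral of this expression is at most $Ch^2\ell\|g\|$. Finally, $Y(t)=0$ and $|Y(0)|\le Ch^2\|g\|$. Integrate in $s$ and take the supremum over $\chi$. ∎

*Proof of Theorem 2.* Let $S_h^\eta$ be the scheme with $A_j(r)+\eta r$ in place of $A_j(r)$. By (4.7) and Lemma 7,
$$
\|S_h^\eta(t)u_0-S_{2h}^\eta(t)u_0\|\le C\sqrt{hV_0\big((1+\ell(\eta))\|u_0\|+btV_0\big)}. \tag{6.2}
$$

Next apply (3.1) to $u=S_h^\eta(\cdot)u_0$ and $v=S_h(\cdot)u_0$. Convection contributes at most $CbhV_0/\varepsilon$ to the integrand. The common diffusion terms are nonpositive by (4.1). For the added viscosity, we have
$$
H\,\Delta_{j,h}u(x)\le\Delta_{j,h}\big(u(\cdot)-v(y)\big)^+(x),
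$$
so by (3.2) it contributes at most $C\eta V_0/\varepsilon$. Minimizing over $\varepsilon$ gives
$$
\|S_h^\eta(t)u_0-S_h(t)u_0\|\le CV_0\sqrt{t(\eta+bh)}. \tag{6.3}
$$

Use (6.3) at the meshes $h$ and $2^{-n}h$, and sum (6.2) over the meshes between them. Letting $n\to\infty$ and using Lemma 2 proves the estimate.

In the three listed cases, for small $\eta$, the quantity $\ell(\eta)$ is respectively $O(\log(1/\eta))$, $O(\eta^{-1/2})$ and $O(\eta^{-1})$. Take $\eta=h$, $h^{2/3}$ and $h^{1/2}$. ∎

## Appendix: proof of Lemma 2

Extend $f$ and $A_j$ by constants outside $I$. For continuous $\psi$, put $\zeta_j^\psi(r)=\int_0^r\psi\sqrt{A_j'}$, and write $\zeta_j=\zeta_j^1$. A bounded function $u\in C([0,\infty);L^1_{\rm loc})$ with $u(0)=g$ is an *entropy solution* of (1.2) if:

1. $\partial_{\lambda_j}\zeta_j(u)\in L^2_{\rm loc}([0,\infty)\times\mathbb R^d)$ for each $j$.
2. $\partial_{\lambda_j}\zeta_j^\psi(u)=\psi(u)\,\partial_{\lambda_j}\zeta_j(u)$ for every continuous $\psi$.
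3. For every convex $\Theta\in C^2$, with $q'=\Theta'f'$ and $B_j'=\Theta'A_j'$, we have in distributions
$$
\partial_t\Theta(u)+\operatorname{div}q(u)-\sum_j\partial_{\lambda_j}^2B_j(u)\le-\Theta''(u)\sum_j|\partial_{\lambda_j}\zeta_j(u)|^2 .
$$

For bounded data, a locally Lipschitz flux and a locally bounded diffusion matrix, there is exactly one entropy solution. See [5] and, in this form, [1, §2.3]. For (1.1) it is the Kružkov–Carrillo solution used in [15, 16].

By Lemma 1, the functions $u_h=S_h(\cdot)g$ are uniformly bounded, have uniformly bounded variation, and are equicontinuous in time with values in $L^1$. They are therefore precompact in $C([0,t];L^1_{\rm loc})$ for each $t$. Let $u$ be a limit point as $h\to0$. We check the three conditions.

*Condition 1.* By Cauchy–Schwarz, $(\delta_z\zeta_j(u_h))^2\le\delta_zu_h\,\delta_zA_j(u_h)$. Lemma 1(iv) with $\Lambda(r)=r$ then bounds $h^{-1}\delta_{h\lambda_j}\zeta_j^\psi(u_h)$ in $L^2$ for each $\psi$. These quotients converge weakly to $\partial_{\lambda_j}\zeta_j^\psi(u)$.

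*Condition 2.* Let $\zeta_j^{-1}$ be a monotone right inverse of $\zeta_j|_I$. On $I$ we have $\zeta_j^\psi=\Xi\circ\zeta_j$, where $\Xi$ is Lipschitz and $\Xi'=\psi\circ\zeta_j^{-1}$. The identity $\zeta_j^{-1}(\zeta_j(u))=u$ can fail only where $\zeta_j(u)$ lies in a fixed countable set. There $\partial_{\lambda_j}\zeta_j(u)=0$ almost everywhere. Condition 2 now follows from the Sobolev chain rule on lines.

*Condition 3.* Inequality (2.1) does not require $\Lambda(0)=0$. Use it with $\Lambda=\Theta'$ and test against $0\le\chi\in C_c^\infty$. We have $Q_i\to q_i(u)$ in $L^1_{\rm loc}$, with the normalization $q(0)=0$, so all terms except the last pass to the limit. Put $\psi=\sqrt{\Theta''}$ and $z=h\lambda_j$. By (2.2) and Cauchy–Schwarz,
$$
h^{-2}\iint\chi\,(n_{j,z}+n_{j,-z})\ge\iint\min\{\chi,\chi(\cdot+z)\}\,\big|h^{-1}\delta_z\zeta_j^\psi(u_h)\big|^2 .
$$
Weak lower semicontinuity and Condition 2 give Condition 3.

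Uniqueness gives convergence of the whole family and the semigroup property. The stated bounds follow from Lemma 1 by lower semicontinuity. ∎
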